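\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cal}[1]{\mathcal{#1}}
\newcommand{\T}{{\cal T}}
\newcommand{\Tb}{\overline{{\cal T}}}
\newcommand{\CG}{{\cal C\cal G}}
\newcommand{\PML}{{\cal P\cal M\cal L}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\title[Ending laminations and the Tits boundary]
{Ending laminations and the Tits boundary of the Weil-Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an oriented surface of genus $g$ with $m$ punctures and
$\kappa=3g-3+m\geq 2$. We determine what is classified by the ending
lamination of a Weil-Petersson geodesic ray when this lamination is minimal
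and fills $S$. Such laminations are in bijection with the components of the
Tits boundary which avoid the boundaries of all strata of noded surfaces.
For $\kappa\geq 4$ these components need not be points. We construct a
uniquely ergodic lamination which is the ending lamination of a simplex of
dimension $\lfloor \kappa/2\rfloor-1$ of rays which issue from one point and
pairwise diverge linearly. Thus filling ending laminations determine
Weil-Petersson geodesics if and only if $\kappa\leq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be an oriented surface of genus $g\geq 0$ with $m\geq 0$ punctures
whose \emph{complexity} $\kappa=3g-3+m$ is at least two. The mapping class
group ${\rm Mod}(S)$ acts on the Teichm\"uller space $\T(S)$, and it preserves
both the Teichm\"uller metric and the Weil-Petersson metric.

Geodesics for the \emph{Teichm\"uller metric} are classified by measured
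laminations. A biinfinite geodesic is determined by its vertical and its
horizontal projective measured lamination. If these are uniquely ergodic, then
their supports already determine the geodesic, and rays with the same filling
uniquely ergodic vertical lamination are asymptotic \cite{M80}.

The \emph{Weil-Petersson metric} is negatively curved and incomplete. Its
completion $\Tb(S)$ is a ${\rm CAT}(0)$-space which is obtained by adding
strata of noded surfaces. Brock, Masur and Minsky \cite{BMM10} attached to
every Weil-Petersson ray an \emph{ending lamination}. They proved that a ray
which returns infinitely often to a compact subset of moduli space is
determined, up to its starting point, by this lamination. Modami \cite{Mo16}
extended the theorem to rays with narrow end invariants and bounded annular
coefficients. Hamenst\"adt \cite{H15} matched geodesics for the two metrics
which have the same laminations. She obtained a conjugacy of the Teichm\"uller
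flow into the Weil-Petersson flow on a set of full mass for every invariant
probability measure, and she pointed out that the space of all Weil-Petersson
geodesics lacks an equally simple description.

Some strata are metric products, and the ending lamination of a ray asymptotic
to such a stratum does not record the speeds in the factors (compare
\cite{BLMR20}). The laminations which occur in this way do not fill $S$. So
the basic question is whether an ending lamination which is \emph{minimal and
fills $S$} determines the ray. To our knowledge this has remained open. We
show that the answer is negative, and we identify what such a lamination does
determine.

\begin{definition}
Let $\partial\Tb(S)$ be the set of asymptote classes of infinite rays in
$\Tb(S)$, equipped with the Tits metric. A \emph{component} of
$\partial\Tb(S)$ is a maximal set of points at pairwise finite Tits distance.
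It is \emph{irreducible} if it does not contain the class of any ray which
consists of noded surfaces. For a minimal filling lamination $\lambda$, let
$\partial_\lambda\subset\partial\Tb(S)$ be the set of classes of rays in
$\T(S)$ with ending lamination $\lambda$.
\end{definition}

Our first result requires no recurrence and no combinatorial assumption.

\begin{theo}\label{classify}
\begin{enumerate}
\item The map $\lambda\to\partial_\lambda$ is a bijection from the set of
minimal filling laminations onto the set of irreducible components of
$\partial\Tb(S)$.
\item The Tits diameter of $\partial_\lambda$ is at most $2\pi$. If $\lambda$
is uniquely ergodic, then $\partial_\lambda$ has radius at most $\pi/2$.
\item Every point of $\partial_\lambda$ is joined to every point of
$\partial\Tb(S)-\partial_\lambda$ by a unique biinfinite geodesic in $\T(S)$.
\end{enumerate}
\end{theo}

The main result is that irreducible components can be large. Put
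\[\Sigma^{r-1}=\{u\in\mathbb{R}^r\mid |u|=1,\ u_k\geq 0\text{ for all }k\}.\]

\begin{theo}\label{simplex}
Let $\kappa\geq 4$ and $r=\lfloor\kappa/2\rfloor$. There is a uniquely ergodic
minimal filling lamination $\lambda$ such that $\partial_\lambda$ contains an
isometric copy of the spherical simplex $\Sigma^{r-1}$. Thus from any point of
$\T(S)$ there issue Weil-Petersson rays $\rho_u$ $(u\in\Sigma^{r-1})$ with
ending lamination $\lambda$ and
\[\lim_{t\to\infty}\frac{1}{t}\,d_{WP}(\rho_u(t),\rho_v(t))=|u-v|.\]
\end{theo}

By \cite{BLMR19}, all these rays converge to the same point of the Thurston
boundary. For even $\kappa$ the dimension is optimal. Indeed, a simplex of
dimension $r-1$ in $\partial\Tb(S)$ gives a flat sector of dimension $r$ in an
asymptotic cone, and this forces $r\leq\lfloor(\kappa+1)/2\rfloor$
\cite{BeM08}. The bound $\kappa\geq4$ is optimal as well. This is a consequence
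of Theorem \ref{classify} and the work of Brock and Farb \cite{BF06} and of
Brock and Masur \cite{BM08}, who also describe the boundary in low complexity.

\begin{theo}\label{small}
If $\kappa\leq 3$, then each set $\partial_\lambda$ is a single point.
\end{theo}

For the two geodesic flows we obtain

\begin{coro}\label{flows}
Let $\lambda_-\not=\lambda_+$ be minimal filling laminations. The
Weil-Petersson geodesics with backward ending lamination $\lambda_-$ and
forward ending lamination $\lambda_+$ are in bijection with
$\partial_{\lambda_-}\times\partial_{\lambda_+}$.
\begin{enumerate}
\item If $\kappa\leq 3$, then there is exactly one such geodesic.
\item If $\kappa\geq4$, then there is a dense set of Teichm\"uller geodesics
with uniquely ergodic filling laminations, each of which shares its laminations
with a family of Weil-Petersson geodesics parametrized by
$\Sigma^{r-1}\times\Sigma^{r-1}$. No two members of such a family are at finite
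Hausdorff distance.
\end{enumerate}
\end{coro}

In particular, for $\kappa\geq 4$ the conjugacy of \cite{H15} can not be
extended to a bijection between all geodesics with uniquely ergodic filling
laminations which preserves the laminations. We do not determine the isometry
type of $\partial_\lambda$ in general.

The strategy for Theorem \ref{classify} is to apply a theorem of Caprace and
Lytchak \cite{CL10} to the sublevel sets of length functions, and to show that
paths of linear length which stay far from a basepoint make only limited
progress in the curve graph. For other results on visibility see
\cite{BMM10,Mo16,MMo20}.

For Theorem \ref{simplex} we move $r$ disjoint subsurfaces around $S$, one at a
time. Each position gives a flat $r$-dimensional box in a stratum. If the sizes
of the boxes grow fast enough, then their union looks like a Euclidean orthant
at all large scales, although it follows a quasi-geodesic in the curve graph.
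Chains of flats with a similar effect on the boundary occur in the examples of
Croke and Kleiner \cite{CK00} and in cube complexes \cite{Ha13}. Unique
ergodicity is achieved by inserting Dehn twists, which cost no Weil-Petersson
length. A divergent Teichm\"uller geodesic with uniquely ergodic vertical
lamination was constructed by Cheung and Masur \cite{CM06}.

The organization of this work is as follows. Section \ref{bounded} collects the
tools and studies rays along which a lamination has bounded length. Theorem
\ref{classify} is proved in Section \ref{components}. Section \ref{corner}
shows that geodesics pass near the corners between consecutive boxes. Section
\ref{moving} contains the combinatorial part of the construction, and Theorem
\ref{simplex} is proved in Section \ref{rays}. In Section \ref{low} we deduce
Theorem \ref{small} and Corollary \ref{flows}.

{\bf Notation:} We write $d=d_{WP}$, and $[x,y]$ is a geodesic from $x$ to $y$.
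Rays have unit speed. Curves are essential simple closed curves up to isotopy.
Subsurfaces are essential, connected and of complexity at least one.

\section{Rays along which a lamination has bounded length}\label{bounded}

In this section we describe the sets $\partial_\lambda$ in terms of length
functions. We begin with the facts about the Weil-Petersson metric which we
need; see \cite{W87,W03,W08,DW03}.

\begin{enumerate}
\item[(W1)] For a multicurve $c$, the set $\Tb(c)\subset\Tb(S)$ of surfaces in
which the components of $c$ are nodes is closed and convex. It is isometric to
the product of the completed Teichm\"uller spaces of the components of $S-c$.
The nodes of an interior point of a geodesic segment are the common nodes of
its endpoints. In particular, a ray in $\Tb(S)$ which starts in $\T(S)$ stays
in $\T(S)$.
\item[(W2)] The length $\ell_\mu$ of a measured lamination $\mu$ is convex on
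$\T(S)$. The length of a curve $\alpha$ extends to a continuous convex function
$\Tb(S)\to[0,\infty]$, and $d(x,\Tb(\alpha))\leq\sqrt{2\pi\ell_\alpha(x)}$.
\end{enumerate}

Choose for each $x\in\Tb(S)$ a Bers decomposition, i.e. a pants decomposition
of uniformly bounded length, which contains the nodes of $x$. Let $\Upsilon(x)$
be one of its curves, viewed as a vertex of the curve graph $\CG(S)$. A curve
\emph{misses} a subsurface $Y$ if it can be isotoped off $Y$, and otherwise it
\emph{cuts} $Y$. For multicurves $c,c'$ which cut $Y$, let $d_Y(c,c')$ be the
diameter of the union of their subsurface projections to $\CG(Y)$. For points
of $\Tb(S)$ we use their Bers decompositions. Two subsurfaces \emph{overlap} if
the boundary of each cuts the other. There is a number $M=M(S)\geq1$ such that
the following holds.

\begin{enumerate}
\item[(C1)] $\CG(S)$ is hyperbolic \cite{MM99}. Its Gromov boundary is the set
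of minimal filling laminations. A sequence of curves, or of such laminations,
converges to $\lambda$ if and only if all accumulation points in $\PML$ of
transverse measures on its terms are supported in $\lambda$ \cite{Kl99,H06}.
\item[(C2)] The projection to $\CG(Y)$ of a multicurve has diameter at most
$M$. If $Y\not=S$, then so does the projection of a geodesic in $\CG(S)$ all of
whose vertices cut $Y$ \cite{MM00}.
\item[(C3)] If $Y,Y'$ overlap and $Q$ is a pants decomposition, then
$d_Y(Q,\partial Y')\leq M$ or $d_{Y'}(Q,\partial Y)\leq M$ \cite{Be06}.
\item[(C4)] For every sufficiently large threshold, $d(x,y)$ agrees up to
multiplicative and additive constants with the sum of those numbers $d_Y(x,y)$
$(Y\subseteq S)$ which exceed the threshold \cite{MM00,B03}. In particular the
projections are uniformly coarsely Lipschitz. If $Y$ has complexity one, then
the projection $\Tb(Y)\to\CG(Y)$ is a quasi-isometry.
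\item[(C5)] If $Y\not=S$ and $d_Y(x,y)>M$, then
$d(x,\Tb(\partial Y))\leq Md(x,y)+M$. Namely, a hierarchy path from $x$ to $y$
is a uniform quasi-geodesic which passes through a pants decomposition
containing $\partial Y$ \cite{MM00}.
\end{enumerate}

If rays $\rho,\rho'$ have the same origin and represent
$\xi,\xi'\in\partial\Tb(S)$, then $d(\rho(t),\rho'(t))/t$ increases to
$2\sin(\angle(\xi,\xi')/2)$, where $\angle$ is the angle metric. The Tits
metric is the associated length metric, and it agrees with $\angle$ whenever
$\angle<\pi$ (Chapter II.9 of \cite{BH99}). Thus two points lie in the same
component if and only if they are joined by a finite chain in which consecutive
angles are smaller than $\pi$.

By \cite{BeM08}, compact subsets of asymptotic cones of $\Tb(S)$ have uniformly
bounded dimension. By \cite{K99}, this means that $\Tb(S)$ has finite
telescopic dimension. Therefore Theorem 1.1 of \cite{CL10} applies and gives

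\begin{theorem}\label{CL}
Consider a nested family of nonempty closed convex subsets of $\Tb(S)$ with
empty intersection. The intersection of their ideal boundaries is nonempty and
has intrinsic radius at most $\pi/2$. In particular, its Tits diameter is at
most $\pi$.
\end{theorem}

For a nonzero measured lamination $\mu$, let $A(\mu)\subset\partial\Tb(S)$ be
the set of classes of rays in $\T(S)$ along which $\ell_\mu$ is bounded.

\begin{lemma}\label{A}
\begin{enumerate}
\item The function $\ell_\mu$ is nonincreasing along every ray in $\T(S)$ which
represents a point of $A(\mu)$.
\item For a curve $\alpha$, the set $A(\alpha)$ is the ideal boundary of
$\Tb(\alpha)$.
\item If $\mu$ is not a weighted multicurve, then $A(\mu)$ is nonempty and has
intrinsic radius at most $\pi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\epsilon>0$ let $C(\epsilon)$ be the closure in $\Tb(S)$ of the set
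$\{x\in\T(S)\mid\ell_\mu(x)\leq\epsilon\}$. It is convex. It is nonempty since
$\ell_\mu$ tends to zero along a Teichm\"uller ray with vertical lamination
$\mu$.

A point $\xi$ lies in $A(\mu)$ if and only if it lies in $\partial C(\epsilon)$
for some $\epsilon$. In this case let $x\in\T(S)$. For large $\epsilon'$ the
closed convex set $C(\epsilon')$ contains $x$, and hence it contains the ray
from $x$ to $\xi$. So $\ell_\mu$ is bounded along this ray, and by convexity it
is nonincreasing. This proves (1). It also shows that
$A(\mu)=\partial C(\epsilon)$ for \emph{every} $\epsilon>0$. Part (2) now
follows from (W2).

For (3), let $x\in\Tb(S)$. Since $\mu$ is not a multicurve, it intersects some
curve of the Bers decomposition of $x$. This curve has bounded length near $x$,
so by the collar lemma $\ell_\mu$ has a positive lower bound near $x$. Thus the
sets $C(\epsilon)$ have empty intersection, and Theorem \ref{CL} applies.
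\end{proof}

Let $\rho$ be a ray in $\T(S)$. An \emph{ending measure} of $\rho$ is a limit
in $\PML$ of pairwise distinct Bers curves of points on $\rho$. A
\emph{pinching curve} is a curve whose length tends to zero along $\rho$. The
\emph{ending lamination} is the union of the pinching curves and the supports
of the ending measures. A ray of finite length which can not be extended has a
pinching curve, so only infinite rays concern us. An infinite ray has ending
measures, because the surfaces with a given Bers decomposition form a bounded
set. By Section 2 of \cite{BMM10}, ending measures have bounded length along
$\rho$, and a measured lamination of bounded length along $\rho$ has zero
intersection number with all ending measures and pinching curves.

\begin{lemma}\label{ending}
For a minimal filling lamination $\lambda$ and an infinite ray $\rho$ in
$\T(S)$, the following are equivalent.
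\begin{enumerate}
\item The ending lamination of $\rho$ is $\lambda$.
\item Some measured lamination with support $\lambda$ has bounded length along
$\rho$.
\item $\Upsilon(\rho(t))\to\lambda$ as $t\to\infty$.
\end{enumerate}
In particular, $\partial_\lambda$ is the union of the sets $A(\mu)$ with
${\rm supp}(\mu)=\lambda$, and it is disjoint from $A(\alpha)$ for every curve
$\alpha$.
\end{lemma}
\begin{proof}
Let $\mu$ have support $\lambda$. Every measured lamination which does not
intersect $\mu$ is supported in $\lambda$. So the facts just quoted show that
(1) and (2) are equivalent, and that in this case no curve has bounded length
along $\rho$. By convexity, no curve is then a Bers curve at arbitrarily large
times. Hence all accumulation points of $\Upsilon(\rho(t))$ in $\PML$ are
ending measures, and (3) follows from (C1). Conversely, (3) and (C1) provide an
ending measure with support $\lambda$, which gives (2).
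\end{proof}

\section{Components of the Tits boundary}\label{components}

The goal of this section is the proof of Theorem \ref{classify}. We first
record a consequence of the distance formula.

\begin{lemma}\label{window}
There is a number $b>0$ with the following property. Let $x,y,z,w\in\T(S)$ and
assume that geodesics $[\Upsilon x,\Upsilon z]$ and $[\Upsilon y,\Upsilon w]$
in $\CG(S)$ are at distance at least $b$. Then
\[d(x,z)\leq b\,(d(x,y)+d(z,w)+1).\]
\end{lemma}
\begin{proof}
Let $Y\not=S$. Curves which miss $Y$ are at distance at most two from each
other, so all vertices of one of the two geodesics cut $Y$. By (C2), either
$d_Y(x,z)\leq3M$ or $d_Y(y,w)\leq 3M$. In both cases
\[d_Y(x,z)\leq d_Y(x,y)+d_Y(z,w)+3M.\]
The same inequality, with another additive constant, holds for $Y=S$. Namely,
quadrangles in $\CG(S)$ are thin, so for large $b$ the side
$[\Upsilon x,\Upsilon z]$ lies in a uniform neighborhood of
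$[\Upsilon x,\Upsilon y]\cup[\Upsilon z,\Upsilon w]$. Now apply (C4), with a
larger threshold for the pair $(x,z)$ than for the other two pairs.
\end{proof}

\begin{proposition}\label{closed}
If $\xi\in\partial_\lambda$ and $\angle(\xi,\xi')<\pi$, then
$\xi'\in\partial_\lambda$.
\end{proposition}
\begin{proof}
Let $\rho,\rho'$ be the rays from a point $X\in\T(S)$ to $\xi,\xi'$, and put
$a=1-\sin(\angle(\xi,\xi')/2)>0$. The segment $[\rho'(t),\rho(t)]$ has length
at most $2(1-a)t$. Hence its distance from $X$ is at least $at$.

Assume that $\xi'\notin\partial_\lambda$. By Lemma \ref{ending} there is a
sequence $t_n\to\infty$ such that the Gromov products of $\Upsilon\rho'(t_n)$
and $\lambda$, based at $\Upsilon X$, are bounded. On the other hand,
$\Upsilon\rho(t_n)\to\lambda$.

Fix an integer $N>2b/a$ and a large integer $D$. Let $\beta$ be a geodesic in
$\CG(S)$ from $\Upsilon X$ to a curve which is sufficiently close to $\lambda$,
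and let $\Pi$ be a shortest distance projection onto $\beta$. By hyperbolicity
there is an integer $R$ such that for all large $n$ the point
$\Pi\Upsilon\rho'(t_n)$ lies before $\beta(R)$ and the point
$\Pi\Upsilon\rho(t_n)$ lies beyond $\beta(R+ND)$. For $0\leq j\leq N$ choose
$z_j\in\T(S)$ so that $\beta(R+jD)$ is a Bers curve for $z_j$. These points do
not depend on $n$.

The map $\Pi\Upsilon$ is coarsely Lipschitz. So $[\rho'(t_n),\rho(t_n)]$
contains points $x_0,\dots,x_N$, in this order, such that $\Pi\Upsilon x_j$ is
uniformly close to $\beta(R+jD)$. Then the whole geodesic
$[\Upsilon x_j,\Upsilon z_j]$ projects uniformly close to $\beta(R+jD)$. If $D$
was chosen large enough, depending only on $S$, these geodesics are pairwise at
distance at least $b$. Lemma \ref{window} yields
\[at_n\leq d(X,x_{j-1})\leq b\,d(x_{j-1},x_j)+c\qquad(1\leq j\leq N),\]
where $c$ does not depend on $n$. Summation gives $Nat_n\leq2bt_n+Nc$, which is
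false for large $n$.
\end{proof}

The space $\Tb(S)$ is not locally compact. Nevertheless, Theorem \ref{CL} gives
the usual visibility statement.

\begin{lemma}\label{line}
Points $\xi,\eta$ in different components of $\partial\Tb(S)$ are joined by a
biinfinite geodesic in $\Tb(S)$.
\end{lemma}
\begin{proof}
Let $f$ be the sum of Busemann functions of $\xi$ and $\eta$. It is convex, and
it is nonincreasing along rays to $\xi$ and along rays to $\eta$. So both
points lie in the ideal boundary of every nonempty sublevel set of $f$. By
Theorem \ref{CL}, these sets have a common point $x$, which is a minimum of
$f$. Let $p,q$ be the points at distance $s$ from $x$ on the rays to
$\xi,\eta$. Busemann functions are one-Lipschitz, so the value of $f$ at the
midpoint of $[p,q]$ is at most $f(x)-2s+d(p,q)$. Hence $d(p,q)=2s$ for all $s$,
and the two rays form a geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
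By Lemmas \ref{A} and \ref{ending}, the set $\partial_\lambda$ is nonempty, and
it has radius at most $\pi/2$ if $\lambda$ is uniquely ergodic. If $\mu,\mu'$
both have support $\lambda$, then $A(\mu)\cap A(\mu')$ contains the nonempty
set $A(\mu+\mu')$. So the Tits diameter of $\partial_\lambda$ is at most
$2\pi$. This is part (2). Together with Proposition \ref{closed} it shows that
$\partial_\lambda$ is a component. This component is irreducible because it
avoids the sets $A(\alpha)$, and by Lemma \ref{ending} it determines $\lambda$.

Now let $\xi$ be a point which lies in no set $\partial_\lambda$, and let $\mu$
be an ending measure of a ray to $\xi$. Then $\xi\in A(\mu)$, and $\mu$ does
not fill $S$. If $\mu$ is a weighted multicurve, then $\xi\in A(\alpha)$ for a
component $\alpha$ of $\mu$. Otherwise choose a curve $\alpha$ which does not
intersect $\mu$. By Lemma \ref{A}, the set
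$A(\mu+\alpha)\subset A(\mu)\cap A(\alpha)$ is nonempty and lies in the
component of $\xi$. In both cases this component is not irreducible. Part (1)
follows.

For part (3), Lemma \ref{line} provides a geodesic in $\Tb(S)$. By (W1) all its
points have the same nodes, and there are none since $\partial_\lambda$ avoids
the sets $A(\alpha)$. Two such geodesics with the same endpoints would bound a
flat strip in $\T(S)$, which is impossible in negative curvature.
\end{proof}

\section{Geodesics around a corner}\label{corner}

Call a subsurface \emph{small} if it is a one-holed torus or a four-holed
sphere. Two distinct small subsurfaces are either disjoint or they overlap.
Here disjoint subsurfaces may have common boundary curves. By (W1) we have
$\Tb(\partial Y)=\Tb(Y)\times\Tb(S-Y)$. A geodesic segment in $\Tb(\partial Y)$
\emph{moves in $Y$} if its second coordinate is constant.

We show that segments which move in overlapping subsurfaces continue each other
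up to a sublinear error. The estimate does not depend on the subsurfaces, and
it does not depend on the length of the second segment.

\begin{proposition}\label{cornerprop}
For all $\epsilon,K>0$ there is a number $L(\epsilon,K)$ with the following
property. Let $Y,Y'$ be overlapping small subsurfaces. Let $[A,E]$ be a segment
of length $L\geq L(\epsilon,K)$ which moves in $Y$. Let $\gamma$ be a segment of
length at least $L$ which moves in $Y'$ and starts at a point $E'$ with
$d(E,E')\leq K$. Then for every $B\in\gamma$ the geodesic $[A,B]$ passes within
distance $\epsilon L$ of $E$.
\end{proposition}
\begin{proof}
Let $\delta>0$ be small, and let $L$ be large compared to $K$ and $1/\delta$.
The letter $C$ denotes constants which depend only on $S$. Let $B_0\in\gamma$
be the point at distance $L$ from $E'$. We claim that
\begin{equation}\label{excess}
d(A,B_0)\geq 2L-C\delta L.
\end{equation}

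The Bers decompositions of all points of $\Tb(\partial Y')$, including $E'$,
contain the multicurve $\partial Y'$, which cuts $Y$. Therefore
\begin{equation}\label{pinned}
d_Y(y,E)\leq C(K+1)\quad\text{for all }y\in\Tb(\partial Y').
\end{equation}
By convexity, the points of $[A,B_0]$ within distance $\delta L$ of
$\Tb(\partial Y)$ form an initial segment $[A,x]$. The points within distance
$\delta L$ of $\Tb(\partial Y')$ form a terminal segment $[x',B_0]$. Cut
$[x,B_0]$ into at most $C/\delta$ pieces of length at most $\delta L/2M$. By
(C5), the endpoints of each piece have $d_Y$-distance at most $M$. With
(\ref{pinned}) we get
\[d_Y(x,E)\leq C/\delta+C(K+1)\leq\delta L.\]
In the same way, $d_{Y'}(x',E')\leq\delta L$.

Let $z$ be the one of the points $x,x'$ which is closer to $A$. Then $z$ is
within distance $\delta L$ of some $\bar z\in\Tb(\partial Y)$. Moreover
$d_Y(z,E)\leq C\delta L$. For $z=x$ this was just shown, and for $z=x'$ it
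follows from (\ref{pinned}). By (C4), the coordinates of $\bar z$ and $E$ in the
factor $\Tb(Y)$ are at distance at most $C\delta L$. The coordinates of $A$ and
$E$ in this factor are at distance $L$. Hence $d(A,z)\geq L-C\delta L$. The same
argument in the factor $\Tb(Y')$ shows that $d(x',B_0)\geq L-C\delta L$. The
segments $[A,z]$ and $[x',B_0]$ have disjoint interiors, and (\ref{excess})
follows.

If $B\in[E',B_0]$, then (\ref{excess}) implies
$d(A,E')+d(E',B)-d(A,B)\leq C\delta L$. If $B$ lies beyond $B_0$, then the
comparison angle at $E'$ between $A$ and $B$ is at least the one between $A$ and
$B_0$, which by (\ref{excess}) is at least $\pi-C\sqrt\delta$. In both cases,
comparison with a Euclidean triangle shows that
$d(E',[A,B])\leq C\sqrt{\delta}L$. It remains to choose $\delta$ small in terms
of $\epsilon$.
\end{proof}

\section{Moving subsurfaces}\label{moving}

In this section and the next we assume that $\kappa\geq4$, and we put
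$r=\lfloor\kappa/2\rfloor$. A \emph{configuration} is an ordered $r$-tuple of
distinct, pairwise disjoint small subsurfaces. A \emph{move} replaces one entry
by a small subsurface which overlaps it and is disjoint from the other entries.
A family of subsurfaces \emph{fills} $S$ if no curve misses all of them.

\begin{lemma}\label{puzzle}
There is a periodic sequence of configurations ${\cal Z}_0,{\cal Z}_1,\dots$ in
which consecutive terms differ by a move and whose entries fill $S$.
\end{lemma}
\begin{proof}
Cut $g$ disjoint one-holed tori off $S$. Decompose the remaining planar surface
into a chain of pairs of pants $p_1,\dots,p_k$, where $p_i$ is adjacent to
$p_{i+1}$. Here $k=g+m-2\geq1$. Since $\kappa=2g+k-1$, we have $r=g+j$ with
$j=\lfloor(k-1)/2\rfloor$. Let ${\cal Z}_0$ consist of the tori and of the
four-holed spheres $p_{2i-1}\cup p_{2i}$ $(1\leq i\leq j)$. Call a pair of pants
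\emph{free} if it lies outside all entries of the current configuration. At the
start $p_{2j+1},\dots,p_k$ are free.

Let $P$ be the pants decomposition which consists of the curves between
consecutive $p_i$, the boundaries of the tori, and one curve in each torus.
Moves are reversible, and a curve which does not belong to $P$ intersects $P$.
So it suffices to show that each curve of $P$ is a nonperipheral curve in an
entry of a configuration which can be reached from ${\cal Z}_0$.

This is clear for the curves inside the tori. If $j\geq1$, then we can shift the
four-holed spheres one step to the right, one after the other, beginning with
the last. If $k=2j+2$, then the last one can be shifted twice. In this way every
$p_i\cup p_{i+1}$ is reached.

Next let $t$ be one of the tori. During the shifts there is a moment at which
$\partial t$ bounds either a free pair of pants or a four-holed sphere adjacent
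to a free pair of pants. In the second case the union of the two is a five-holed
sphere, and a move inside it makes $\partial t$ bound a free pair of pants $p$.
Now replace $t$ by the four-holed sphere which is obtained from $t\cup p$ by
cutting along a curve in $t$. It contains $\partial t$ as a nonperipheral curve.

Finally, if $j=0$ and $k=2$, then $g\geq 2$. The four-holed sphere just
constructed can be replaced by $p_1\cup p_2$ in one more move.
\end{proof}

Fix such a sequence, of period $p$. For $n\geq1$ let $Z_n$ be the subsurface
which is removed in the move from ${\cal Z}_{n-1}$ to ${\cal Z}_n$. Every entry
of every configuration is removed at a later move. Otherwise it would belong to
all configurations, and its boundary would miss all entries. So any $p$
consecutive subsurfaces $Z_n$ fill $S$. We also note:
\begin{equation}\label{between}
\text{if $i<n$ and $Z_i=Z_n$, then $Z_j$ overlaps $Z_n$ for some $i<j<n$.}
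\end{equation}
Indeed, the subsurface which replaces $Z_i$ overlaps $Z_n$. Hence it is not an
entry of ${\cal Z}_{n-1}$, and it was removed in between.

Fix a curve $a(Z)$ in each of the finitely many entries $Z$, and write
$a_n=a(Z_n)$. Fix a pants decomposition $Q$ and a curve $v_0\in Q$. There is a
number $K_0$ which bounds $d_Y(Q,c)$ whenever $c$ is $Q$, $\partial Z$ or $a(Z)$
and $c$ cuts the subsurface $Y$. This holds because these multicurves have
bounded intersection number with $Q$.

Let $f_n$ be mapping classes supported in $Z_n$, and put
\[g_0={\rm id},\qquad g_n=f_1\cdots f_n,\qquad Y_n=g_{n-1}Z_n=g_nZ_n.\]
The next proposition and its proof are adapted from the work of Clay, Leininger
and Mangahas \cite{CLM12}. We need constants which do not depend on the $f_n$.

\begin{proposition}\label{quasi}
There is a number $D$ with the following property. If $d_{Z_n}(Q,f_nQ)\geq D$
for all $n$, then $n\to g_nv_0$ is a quasi-geodesic in $\CG(S)$ with constants
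independent of the $f_n$.
\end{proposition}
\begin{proof}
Let $K_1=K_0+M$ and $D=10(K_1+M)$. We have $d_{Y_n}(g_{n-1}Q,g_nQ)\geq D$. A
mapping class supported in a subsurface disjoint from $Z$ does not change
projections to $Z$.

\emph{Step 1: for $a<n\leq b$ we have}
\[d_{Y_n}(g_aQ,g_{n-1}Q)\leq K_1,\qquad d_{Y_n}(g_nQ,g_bQ)\leq K_1.\]
We prove the first inequality by induction on $n-a$; the second is symmetric. If
all $Z_i$ with $a<i<n$ are disjoint from $Z_n$, then the two projections
coincide. Otherwise let $i<n$ be the largest index for which $Z_i$ is not
disjoint from $Z_n$. By (\ref{between}) these subsurfaces overlap, and so do
$Y_i=g_iZ_i$ and $Y_n=g_iZ_n$. By induction,
\[d_{Y_i}(g_aQ,\partial Y_n)\geq D-K_1-K_0>M.\]
Hence $d_{Y_n}(g_aQ,\partial Y_i)\leq M$ by (C3). The projections of $g_iQ$ and
$g_{n-1}Q$ to $Y_n$ coincide, and $d_{Y_n}(\partial Y_i,g_iQ)\leq K_0$. This
completes the induction.

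Since $\partial Y_i=g_i\partial Z_i$ for all $i$, Step 1 implies:
\begin{equation}\label{order}
\text{if $i<j<n$ and $Y_j$ overlaps $Y_i$ and $Y_n$, then }
d_{Y_j}(\partial Y_i,\partial Y_n)>2M.
\end{equation}

\emph{Step 2: there is a number $q$ such that $Y_i$ overlaps $Y_n$ whenever
$n-i\geq q$.}
Write $i\prec n$ if there is a chain $i=j_0<\dots<j_s=n$ with $s\geq1$ in which
no two consecutive subsurfaces $Z_{j_l},Z_{j_{l+1}}$ are disjoint. The
subsurfaces $Z_1,\dots,Z_p$ fill $S$, so the graph which records their overlaps
is connected. By periodicity, $i\prec n$ whenever $n-i$ is large. Thus it
suffices to show, by induction on $n-i$, that $Y_i$ overlaps $Y_n$ if
$i\prec n$.

If $i\prec j\prec n$ for some $j$, then by (\ref{order}) and (C2) the
multicurves $\partial Y_i$ and $\partial Y_n$ intersect, and we are done.
Suppose that there is no such $j$. Then $Z_i$ and $Z_n$ are not disjoint, and by
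(\ref{between}) they overlap. Let $J$ be the set of $j$ with $i\prec j<n$. For
$j\in J$ the subsurface $Z_j$ is disjoint from $Z_n$. For $j'\notin J$ with
$i<j'<n$, the subsurface $Z_{j'}$ is disjoint from $Z_i$ and from all $Z_j$ with
$j\in J$ and $j<j'$. So we can reorder commuting factors and write
$f_{i+1}\cdots f_{n-1}=\varphi\psi$ with $\varphi Z_i=Z_i$ and $\psi Z_n=Z_n$.
Then $Y_i=g_i\varphi Z_i$ and $Y_n=g_i\varphi Z_n$ overlap.

\emph{Step 3: a curve misses at most $2q+p$ of the subsurfaces $Y_n$.}
Otherwise some curve $c$ misses $Y_i$ and $Y_n$ with $n-i\geq 2q+p$. By Step 2,
(\ref{order}) and (C2), it misses $Y_j$ for all $j\in[i+q,n-q]$. For these $j$
the mapping class $g_jg_{j-1}^{-1}$, which is supported in $Y_j$, fixes $c$. So
the curve $g_j^{-1}c$ does not depend on $j$, and it misses $p$ consecutive
subsurfaces $Z_j$. This is impossible.

Now let $a<b$. By Step 1 we have $d_{Y_n}(g_aQ,g_bQ)\geq D-2K_1>3M$ for
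$a<n\leq b$. By (C2), a geodesic from $g_av_0$ to $g_bv_0$ contains for each of
these $n$ a vertex which misses $Y_n$. By Step 3 it has at least $(b-a)/(2q+p)$
vertices. On the other hand, $f_n$ fixes $\partial Z_n$, so the distance between
$g_{n-1}v_0$ and $g_nv_0$ is uniformly bounded.
\end{proof}

Thus the curves $g_nv_0$ converge to a minimal filling lamination. Dehn twists
allow us to make it uniquely ergodic. Let $T_n$ be the Dehn twist about $a_n$.

\begin{lemma}\label{unique}
Let $h_n$ be mapping classes supported in $Z_n$ with
$d_{Z_n}(a_n,h_na_n)\geq D+2K_0$. There are integers $k_n$ such that for
$f_n=h_nT_n^{k_n}$ the curves $g_nv_0$ converge to a uniquely ergodic minimal
filling lamination.
\end{lemma}
\begin{proof}
Since $f_na_n=h_na_n$, Proposition \ref{quasi} applies for every sequence
${\bf k}=(k_n)$. Let $\lambda({\bf k})$ be the limit, and let
$\Delta({\bf k})\subset\PML$ be the compact set of its projective transverse
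measures. Fix a metric on $\PML$. We make two observations.

First, suppose that ${\rm diam}\,\Delta({\bf k})<\epsilon$. Then the same holds
for every sequence which agrees with ${\bf k}$ on a sufficiently long initial
segment. Namely, the quasi-geodesic constants are uniform, so $\lambda({\bf k})$
depends continuously on ${\bf k}$ in the product topology. The claim follows
from (C1).

Second, for any $n$ we can make ${\rm diam}\,\Delta({\bf k})$ arbitrarily small
by changing only $k_n$. Namely,
$\lambda({\bf k})=g_{n-1}h_nT_n^{k_n}\lambda'$, where
$\lambda'=\lim_{l\to\infty}f_{n+1}\cdots f_lv_0$ does not depend on $k_n$. The
projective measures on $\lambda'$ form a compact set of laminations which
intersect $a_n$. On such a set the maps $T_n^{k}$ converge uniformly to the
constant map with value $a_n$ as $k\to\infty$.

Now proceed by induction on $j$. Use the second observation, with an index $n$
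beyond the part of the sequence which has already been fixed, to achieve
diameter less than $1/j$. Then use the first observation to fix a longer initial
segment which guarantees this bound. For the limiting sequence,
$\Delta({\bf k})$ is a point.
\end{proof}

\section{A simplex of rays}\label{rays}

We now prove Theorem \ref{simplex}, using the notations from Section
\ref{moving}. Fix $X\in\T(S)$. We identify a pants decomposition with the point
of $\Tb(S)$ at which all its curves are nodes, and a curve in a small subsurface
$Z$ with the corresponding point of $\Tb(Z)$.

For each of the finitely many configurations ${\cal Z}={\cal Z}_n$ choose a pants
decomposition $Q({\cal Z})$ which contains $\partial Z$ and $a(Z)$ for all entries
$Z$. Let $K$ be an upper bound for the distances between these points and from
these points to $X$. By (C4), we can choose successively mapping classes $h_n$
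as in Lemma \ref{unique} so that the distances $L_n$ in $\Tb(Z_n)$ between $a_n$
and $h_na_n$ satisfy
\begin{equation}\label{growth}
L_n\geq L(2^{-n},K),\qquad L_n\geq 2^n(nK+L_1+\dots+L_{n-1}).
\end{equation}
Here $L(\cdot,\cdot)$ is as in Proposition \ref{cornerprop}. Afterwards choose
$f_n=h_nT_n^{k_n}$ by Lemma \ref{unique}, and let $\lambda=\lim g_nv_0$. The
twists do not change the distances $L_n$, because $f_na_n=h_na_n$. Let
\[\sigma_n:[0,L_n]\to\Tb(Y_n)\]
be the geodesic from $g_{n-1}a_n$ to $g_na_n$.

Put $O_n=g_{n-1}Q({\cal Z}_{n-1})$ and $E_n=g_nQ({\cal Z}_{n-1})$. The segment
$[O_n,E_n]$ moves in $Y_n$ along $\sigma_n$, and $d(E_n,O_{n+1})\leq K$. So
(\ref{growth}) gives
\begin{equation}\label{base}
d(X,O_n)\leq2^{-n}L_n .
\end{equation}

For $1\leq k\leq r$ let $e=e(n,k)\geq n$ be the first move from the $n$-th on
which replaces the $k$-th entry. Then $Z_e$ is the $k$-th entry of
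${\cal Z}_{n-1}$, and $f_n,\dots,f_{e-1}$ are supported in subsurfaces disjoint
from $Z_e$. Hence the $k$-th entry of $g_{n-1}{\cal Z}_{n-1}$ is $Y_e$, and the
coordinate of $O_n$ in the factor $\Tb(Y_e)$ is $\sigma_e(0)$.

For $u\in\Sigma^{r-1}$ let $P_n(u)$ be the point which is obtained from $O_n$ by
replacing, for each $k$, this coordinate by $\sigma_{e(n,k)}(u_kL_n)$. This is
possible since $L_{e(n,k)}\geq L_n$. By (W1),
\begin{equation}\label{flat}
d(O_n,P_n(u))=L_n,\qquad d(P_n(u),P_n(v))=L_n|u-v|.
\end{equation}
Let $c_n^u:[0,L_n]\to\Tb(S)$ be the geodesic of constant speed from $X$ to
$P_n(u)$. By (\ref{base}) and (\ref{flat}), its speed tends to one as
$n\to\infty$.

\begin{lemma}\label{step}
$d(c_{n+1}^u(L_n),P_n(u))\leq 4\cdot2^{-n}L_n$.
\end{lemma}
\begin{proof}
Let $c:[0,L_{n+1}]\to\Tb(S)$ be the geodesic of constant speed from $O_n$ to
$P_{n+1}(u)$. By (\ref{base}) and convexity of the distance, it suffices to show
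that $d(c(L_n),P_n(u))\leq3\cdot2^{-n}L_n$.

Suppose that the $n$-th move changes the $k$-th entry. The configurations
$g_{n-1}{\cal Z}_{n-1}$ and $g_n{\cal Z}_n$ have their other $r-1$ entries in
common. Pinching the boundaries of these entries gives a convex set
\[\prod_{l\not=k}\Tb(Y_{e(n,l)})\times W,\]
where $W$ is the product of the completed Teichm\"uller spaces of the remaining
components. This set contains $O_n$, $P_n(u)$ and $P_{n+1}(u)$. For $l\not=k$,
the $l$-th coordinate of $c$ is $t\to\sigma_{e(n,l)}(u_lt)$. So $c(L_n)$ and
$P_n(u)$ have the same coordinates in these $r-1$ factors.

It remains to consider the factor $W$, which we identify with its copy through
$O_n$. This copy contains the segment $[O_n,E_n]$. It also contains the segment
$\gamma$ which starts at $O_{n+1}$ and moves in $Y_{e(n+1,k)}$ along
$\sigma_{e(n+1,k)}$. The $W$-coordinate of $P_n(u)$ is the point $y$ which
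divides $[O_n,E_n]$ at the fraction $u_k$ of its length. The $W$-coordinate of
$P_{n+1}(u)$ is the point $B\in\gamma$ at distance $u_kL_{n+1}$ from $O_{n+1}$.

We have $|d(O_n,B)-u_kL_{n+1}|\leq L_n+K$. Therefore the $W$-coordinate of
$c(L_n)$ is a point $y'\in[O_n,B]$ with
\[|d(O_n,y')-u_kL_n|\leq(L_n+K)L_n/L_{n+1}\leq2^{-n}L_n.\]
The subsurfaces $Y_n$ and $Y_{e(n+1,k)}$ overlap, since they are the images under
$g_n$ of the two subsurfaces which are exchanged in the $n$-th move. By
Proposition \ref{cornerprop} there is a point $z\in[O_n,B]$ with
$d(z,E_n)\leq2^{-n}L_n$. Let $y''$ divide $[O_n,z]$ at the fraction $u_k$. By
convexity, $d(y,y'')\leq2^{-n}L_n$. Moreover
$|d(O_n,y'')-u_kL_n|\leq2^{-n}L_n$. Both $y'$ and $y''$ lie on $[O_n,B]$, so
$d(y,y')\leq3\cdot2^{-n}L_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simplex}]
By Lemma \ref{step} and convexity,
\[d(c_{n+1}^u(t),c_n^u(t))\leq4\cdot2^{-n}t\qquad(0\leq t\leq L_n).\]
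Since $\Tb(S)$ is complete, the geodesics $c_n^u$ converge locally uniformly to
an infinite ray $\rho_u$ from $X$, and
\[d(\rho_u(L_n),P_n(u))\leq 8\cdot2^{-n}L_n.\]
By (W1) this ray lies in $\T(S)$. Together with (\ref{flat}) we get
$d(\rho_u(L_n),\rho_v(L_n))/L_n\to|u-v|$. The quotient
$d(\rho_u(t),\rho_v(t))/t$ is monotone in $t$, so it tends to $|u-v|$. In other
words, the angle between the endpoints of $\rho_u$ and $\rho_v$ equals the
spherical distance between $u$ and $v$.

We are left with identifying the ending lamination. Let $\alpha_n$ be a component
of $\partial Y_n$. It is a node of $P_n(u)$, so by (W2) the length of the
measured lamination $\mu_n=\alpha_n/\ell_{\alpha_n}(X)$ is at most one along
$c_n^u$. The curve $\alpha_n$ is at uniformly bounded distance from $g_nv_0$ in
$\CG(S)$. By (C1), a subsequence of the $\mu_n$ converges to a measured
lamination $\mu$ with support $\lambda$. By continuity of length on $\T(S)$, we
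have $\ell_\mu\leq1$ along $\rho_u$. Lemma \ref{ending} shows that the ending
lamination of $\rho_u$ is $\lambda$. By Lemma \ref{A}, the same is true for the
asymptotic rays which start at any other point of $\T(S)$.
\end{proof}

\section{Surfaces of low complexity and the two flows}\label{low}

For $\kappa\leq3$ there is no room to move one small subsurface while another one
stays fixed. We use the results of \cite{BF06,BM08} to show that there is no
other source for nontrivial irreducible components.

\begin{proof}[Proof of Theorem \ref{small}]
Suppose that $\partial_\lambda$ is not a point. By Theorem \ref{classify} it
contains a nontrivial Tits geodesic. Let $\rho$ be a ray in $\T(S)$ to a point of
this geodesic. In every asymptotic cone of $\Tb(S)$ with basepoint $\rho(0)$, the
limit of $\rho$ lies in a flat sector of dimension two. For $\kappa=2$ this is
impossible since $\Tb(S)$ is Gromov hyperbolic \cite{BF06}.

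Let $\kappa=3$. Call a curve \emph{central} if it separates $S$ into two small
subsurfaces. By \cite{BM08} and \cite{B03}, the space $\Tb(S)$ is strongly
hyperbolic relative to the sets $\Tb(\alpha)$ with $\alpha$ central. So its
asymptotic cones are tree-graded with respect to limits of these sets. A sector
has no cut points, and hence it lies in one such limit \cite{DS05}. This holds
for all scaling sequences. Therefore there are central curves $\alpha(t)$ such
that $\rho[0,t]$ lies within distance $o(t)$ of $\Tb(\alpha(t))$.

Distinct central curves $\alpha,\alpha'$ intersect, so $\alpha'$ cuts both
components of $S-\alpha$. By (W1) and (C4), the $R$-neighborhoods of
$\Tb(\alpha)$ and $\Tb(\alpha')$ meet in a set of diameter at most $C(R+1)$,
where $C$ depends only on $S$. Hence $\alpha(s)=\alpha(t)$ if $t$ is large and
$t\leq s\leq2t$. So $\alpha(t)$ is eventually a fixed curve $\alpha$. The convex
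function $d(\rho(t),\Tb(\alpha))$ is sublinear and therefore bounded. Then the
endpoint of $\rho$ lies in $A(\alpha)$, contrary to Lemma \ref{ending}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flows}]
The bijection is part (3) of Theorem \ref{classify}, and (1) follows from Theorem
\ref{small}. For (2), let $\lambda$ be as in Theorem \ref{simplex}, and let
$\lambda_-,\lambda_+$ be distinct points of its ${\rm Mod}(S)$-orbit. They are the
horizontal and the vertical lamination of a unique Teichm\"uller geodesic. Every
orbit of ${\rm Mod}(S)$ in $\PML$ is dense, so these geodesics are dense. Each of
the sets $\partial_{\lambda_\pm}$ contains a copy of $\Sigma^{r-1}$, and geodesics
with different pairs of endpoints are at infinite Hausdorff distance.
\end{proof}

\end{document}
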